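\documentclass{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainqi}{Theorem \ref{th:qi}}
\newtheorem*{mainaut}{Corollary \ref{cor:aut}}
\newtheorem*{maintop}{Theorem \ref{th:top}}
\newtheorem*{mainct}{Theorem \ref{th:ct}}
\newtheorem*{mainmin}{Theorem \ref{th:min}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}

\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Homeo}{Homeo}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\HH}{\mathcal{H}}
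\newcommand{\CC}{\mathcal{C}}
\newcommand{\ct}{\partial\iota}
\newcommand{\tr}{\widetilde{\tau}}

\begin{document}
\title{Fiber-preserving quasi-isometries of free group extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\F$ be a free group of finite rank at least $3$, and let $E_\Gamma$ be the extension of $\F$ determined by a finitely generated subgroup $\Gamma\le\Out(\F)$ that contains an atoroidal fully irreducible element. We prove that every quasi-isometry of $E_\Gamma$ that coarsely permutes the cosets of $\F$ is a bounded distance from a commensuration. For $\Aut(\F)$, it is a bounded distance from a left translation. This is the free group counterpart of a theorem of Mosher on surface group extensions.

The proof goes through the Cannon--Thurston map. We show that the homeomorphisms of $\partial\F$ preserving both dual laminations of an atoroidal fully irreducible automorphism form a group in which the mapping torus has finite index. We also deduce that the fibered commensurability class of such an automorphism has a unique minimal element. Masai and Mineyama had proved this under an asymmetry hypothesis.
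\end{abstract}

\subjclass[2020]{Primary 20F65; Secondary 20E36, 20E08, 20F67}
\maketitle

\section{Introduction}

Farb and Mosher \cite{FM} proved that hyperbolic surface-by-free groups are quasi-isometrically rigid. Their argument has two halves. The first shows that a quasi-isometry coarsely permutes the cosets of the surface group. The second shows that a quasi-isometry with this property is close to a commensuration. Mosher \cite{Mos1} later established the second half whenever the monodromy group is finitely generated and contains a pseudo-Anosov element. Together with work of Whyte, this gave the quasi-isometric rigidity of once-punctured mapping class groups \cite{Mos2}. The second half works in the universal cover of a fibered hyperbolic $3$--manifold, where Schwartz's theorem on patterns of geodesics \cite{Sch} is available.

We consider the same problem for extensions of a free group $\F$ of finite rank at least $3$. A subgroup $\Gamma\le\Out(\F)$ has a preimage $E_\Gamma\le\Aut(\F)$, which fits into an exact sequence
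\[1\longrightarrow\F\longrightarrow E_\Gamma\longrightarrow\Gamma\longrightarrow1.\]
These groups include hyperbolic free-by-cyclic groups, the hyperbolic extensions of Dowdall and Taylor \cite{DT}, and $\Aut(\F)$ itself. Here there is no hyperbolic $3$--space to work in, and the boundary of the fiber is a Cantor set with no circular order. To our knowledge, no analogue of Mosher's theorem has appeared in this setting. The purpose of this paper is to prove one.

Let $G$ be a finitely generated group with a subgroup $H$. A quasi-isometry $f\colon G\to E_\Gamma$ is \emph{fiber-preserving} (relative to $H$) if the image of each left coset of $H$ is within uniformly bounded Hausdorff distance of a coset of $\F$. For quasi-isometries of $E_\Gamma$ to itself we always take $H=\F$.

\begin{mainqi}
Let $\Gamma\le\Out(\F)$ be finitely generated and contain an atoroidal fully irreducible element. For every fiber-preserving quasi-isometry $f\colon G\to E_\Gamma$ there are a finite-index subgroup $G_0\le G$ and a homomorphism $G_0\to E_\Gamma$, with finite kernel and finite-index image, at bounded distance from $f|_{G_0}$.
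\end{mainqi}

The group $E_\Gamma$ need not be hyperbolic, and nothing is assumed about $H$. For $\Gamma=\Out(\F)$, we combine the theorem with Bridson and Wade's computation \cite{BW} of the abstract commensurator of $\Aut(\F)$.

\begin{mainaut}
Every fiber-preserving quasi-isometry of $\Aut(\F)$ is within bounded distance of a left translation. The bound depends only on the quasi-isometry constants and the fiber-preserving constant.
\end{mainaut}

Thus the quasi-isometric rigidity of $\Aut(\F)$ is reduced to showing that its quasi-isometries preserve fibers. We do not prove that they do.

\subsection*{Rigidity of the Cannon--Thurston map}
When $E_\Gamma$ is hyperbolic and $\Gamma$ is infinite, Mitra \cite{Mit2} constructed a Cannon--Thurston map $\ct\colon\partial\F\to\partial E_\Gamma$. Kapovich and Lustig \cite{KL2} in the cyclic case, and Dowdall, Kapovich and Taylor \cite{DKT} for convex cocompact $\Gamma$, showed that its identifications are exactly the leaves of the dual laminations of certain $\R$--trees. They combined this with index theory to bound the fibers of $\ct$; see \cite{BHLM} for a recent and more general finiteness theorem.

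We use the same description for a different purpose. The Cannon--Thurston map is natural with respect to fiber-preserving quasi-isometries, while the trees are defined by the algebra of the monodromy. The description therefore makes such quasi-isometries act on the trees, although a priori only by homeomorphisms. Our main technical result says that this is already enough. For $\phi\in\Out(\F)$ atoroidal and fully irreducible, write $G_\phi=E_{\langle\phi\rangle}$, and let $L(T_+)$ and $L(T_-)$ be the dual laminations of its two invariant trees.

\begin{maintop}
The group of all homeomorphisms of $\partial\F$ that preserve both $L(T_+)$ and $L(T_-)$ contains $G_\phi$ as a subgroup of finite index.
\end{maintop}

No equivariance or metric regularity is assumed of these homeomorphisms. By contrast, the theorem of Bestvina, Feighn and Handel \cite{BFH} that the stabilizer of an attracting lamination is virtually cyclic concerns only automorphisms of $\F$. From Theorem~\ref{th:top} we obtain a rigidity statement for the Cannon--Thurston map itself, in the spirit of the rigidity of line patterns in free groups \cite{CM}.

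\begin{mainct}
Let $\Gamma\le\Out(\F)$ and $\Gamma'\le\Out(\F')$ be infinite, purely atoroidal and convex cocompact, with $\Gamma'$ virtually free. Suppose that the boundary map $\alpha$ of a quasi-isometry $\F\to\F'$ descends through the Cannon--Thurston maps to a homeomorphism $\partial E_\Gamma\to\partial E_{\Gamma'}$. Then $\alpha$ is induced by an isomorphism between finite-index subgroups of $\F$ and $\F'$.
\end{mainct}

To prove Theorem~\ref{th:top}, we realize the leaves of one lamination as lines in the tree dual to the other, as in \cite{HM,AHS}. The compact arcs that are intersections of such lines are the vertices of a canonical locally finite graph. They are modeled on bispecial factors in the combinatorics of words \cite{Cas}, and they play the role that maximal rectangles play in Gu\'eritaud's construction of veering triangulations \cite{Gue}. A Haar measure argument then produces an arc whose subarcs all have the same stabilizer. Indecomposability propagates this property through the tree, as in Guirardel's work \cite{Gui}, and forces the symmetry group to be discrete.

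\subsection*{Fibered commensurability}
Calegari, Sun and Wang \cite{CSW} proved that the commensurability class of a pseudo-Anosov map has a unique minimal element, provided orbifolds are allowed. Masai and Mineyama \cite{MM} introduced the corresponding notion for $\Out(\F)$. They obtained a unique minimal element for atoroidal fully irreducibles under an asymmetry condition on ideal Whitehead graphs. Allowing virtually free groups, the analogue of orbifolds, we remove this condition. Definitions are given in Section~\ref{sec:min}.

\begin{mainmin}
The fibered commensurability class of an atoroidal fully irreducible element of $\Out(\F)$ has a minimal element, which is unique up to isomorphism.
\end{mainmin}

\section{Background on trees, laminations and Cannon--Thurston maps}

Throughout, $\F$ and $\F'$ are free groups of finite rank at least $3$.

\subsection{Boundary maps}
The group $\Aut(\F)$ acts faithfully on $\partial\F$, with inner automorphisms acting as left translations. We therefore regard $\F$ and $E_\Gamma$ as subgroups of $\Homeo(\partial\F)$.

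A homeomorphism $\partial\F\to\partial\F'$ is a \emph{$K$--qi map} if it is the boundary map of a $(K,K)$--quasi-isometry, and a \emph{qi map} if this holds for some $K$. Two quasi-isometries with the same boundary map are a finite distance apart. If a homeomorphism conjugates a finite-index subgroup of $\F$ onto one of $\F'$, then it is the boundary map of the resulting isomorphism, since the two maps agree on attracting fixed points.

\subsection{Dual laminations}
Let $\partial^2\F$ be the space of pairs of distinct points of $\partial\F$. A \emph{lamination} is a closed subset of $\partial^2\F$ that is invariant under $\F$ and the flip. Its elements are \emph{leaves}, which we view as lines in a Cayley tree. By compactness, if two laminations are disjoint, then overlaps between a leaf of one and a leaf of the other have bounded length. A point $\xi\in\partial\F$ is \emph{proximal} for a lamination if every word occurring infinitely often in the ray to $\xi$ occurs in a leaf. Endpoints of leaves are proximal.

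For an $\R$--tree $T$ let $\widehat T=\overline T\cup\partial T$, equipped with the observers' topology. The connected subsets of $\widehat T$ are its convex subsets, so homeomorphisms of $\widehat T$ take segments to segments \cite{CHL}. We write $L(T)$ for the dual lamination of an $\F$--tree $T$. The following facts are proved in \cite{LL,CHL,CH2,CHR}; see \cite[Propositions 3.7, 3.8, 3.10 and 3.11]{DKT}.

\begin{proposition}\label{prop:Q}
Let $T$ be a free arational $\F$--tree.
\begin{enumerate}
\item There is an equivariant quotient map $\Q_T\colon\partial\F\to\widehat T$ that identifies distinct points $\xi,\eta$ exactly when $(\xi,\eta)\in L(T)$.
\item The fibers of $\Q_T$ are finite, and the fibers over $\partial T$ are single points.
\item If $\Q_T(\xi)\in\overline T$, then $\xi$ is proximal for $L(T)$.
\item If $T'$ is also free and arational, and some point is proximal for both $L(T)$ and $L(T')$, then $L(T)=L(T')$.
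\end{enumerate}
\end{proposition}

\subsection{Fully irreducible automorphisms}\label{sec:iwip}
Let $\phi\in\Out(\F)$ be atoroidal and fully irreducible, with representative $\Phi\in\Aut(\F)$. The group $G_\phi=\langle\F,\Phi\rangle$ is hyperbolic \cite{Bri}. Choose a train track representative on a graph $\tau$ \cite{BH}, with its Perron--Frobenius metric and stretch factor $\lambda>1$.

Iteration and rescaling produce a free arational tree $T_+$ and an $\F$--equivariant surjection $\pi\colon\tr\to T_+$ from the universal cover of $\tau$. The \emph{attracting lamination} $\Lambda_+$ consists of the lines in $\tr$ whose finite subpaths all occur in iterated images of edges. It is $G_\phi$--invariant and has no isolated leaves, and every edge of $\tr$ lies in a leaf \cite{BFH}. The same constructions for $\phi^{-1}$ give $T_-$ and $\Lambda_-$. We use the following facts.

\begin{proposition}\label{prop:iwip}
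With this notation:
\begin{enumerate}
\item \cite{GJLL,LL} The group $G_\phi$ acts on $T_+$ by homotheties, $\Phi$ has ratio $\lambda$, and $\Q_{T_+}$ is $G_\phi$--equivariant. The map $\pi$ is isometric on each leaf $(\xi,\eta)\in\Lambda_+$ and sends it to the line with ends $\Q_{T_+}(\xi),\Q_{T_+}(\eta)\in\partial T_+$.
\item \cite{GJLL} There is $C_0>0$ such that, for all $x,y\in\tr$, the set $\pi([x,y])$ lies in the $C_0$--neighborhood of $[\pi(x),\pi(y)]$.
\item \cite{CH1} The tree $T_+$ is indecomposable. That is, for nondegenerate arcs $I,J$ there are $w_1,\dots,w_m\in\F$ with $J\subset\bigcup_i w_iI$ and with each $w_iI\cap w_{i+1}I$ nondegenerate.
\item \cite{CHR,KL1} The set of accumulation points of $L(T_-)$ is $\Lambda_+$, and each leaf of $L(T_-)$ shares an endpoint with a leaf of $\Lambda_+$.
\item \cite{BFH,Kap} At every vertex of $\tr$, the graph whose vertices are the directions and whose edges are the turns crossed by leaves of $\Lambda_+$ is connected.
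\end{enumerate}
\end{proposition}

\subsection{Cannon--Thurston maps}
A finitely generated group $\Gamma\le\Out(\F)$ is \emph{convex cocompact} if its orbit map to the free factor complex is a quasi-isometric embedding. It is \emph{purely atoroidal} if its elements of infinite order are atoroidal. If both conditions hold, then $E_\Gamma$ is hyperbolic \cite{DT}. The \emph{Cannon--Thurston relation} of $E_\Gamma$ is the set of pairs in $\partial^2\F$ identified by $\ct$.

\begin{theorem}[Dowdall--Kapovich--Taylor {\cite[Theorem 5.2, Corollaries 5.3 and 5.7]{DKT}}]\label{th:DKT}
Let $\Gamma$ be infinite, purely atoroidal and convex cocompact. There are free arational trees $T_z$, for $z\in\partial\Gamma$, with pairwise distinct dual laminations, such that the Cannon--Thurston relation of $E_\Gamma$ is $\bigcup_zL(T_z)$. If $\phi\in\Gamma$ has infinite order, the trees at its two fixed points are its trees $T_+$ and $T_-$.
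\end{theorem}

In particular, the Cannon--Thurston relation of $G_\phi$ is $L(T_+)\cup L(T_-)$, as first shown in \cite{KL2}. By Proposition~\ref{prop:Q}(4), leaves of $L(T_z)$ and $L(T_{z'})$ have no common endpoint when $z\ne z'$. Finally, $\bigcup_{z\in U}L(T_z)$ is a lamination for each closed set $U\subset\partial\Gamma$; this follows from \cite[Proposition 5.3]{Mit1} and \cite[Theorem 5.2]{DKT}.

\section{Symmetries of the pair of dual laminations}

\begin{convention}
In this section $\phi$ is a fixed atoroidal fully irreducible element. We use the notation of Section~\ref{sec:iwip}, and abbreviate $T=T_+$ and $\Lambda=\Lambda_+$. A \emph{leaf} is a leaf of $\Lambda$, viewed as a line in $\tr$, and a \emph{leaf line} is its image in $T$. We write $\HH_\phi$ for the group in the following theorem.
\end{convention}

\begin{theorem}\label{th:top}
The group of all homeomorphisms of $\partial\F$ that preserve both $L(T_+)$ and $L(T_-)$ contains $G_\phi$ as a subgroup of finite index.
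\end{theorem}

The proof occupies the rest of this section. We begin by passing from $\partial\F$ to $T$.

\begin{lemma}\label{lem:action}
The group $\HH_\phi$ acts faithfully on the set $T$, extending the action of $G_\phi$. The action takes segments to segments and permutes the leaf lines.
\end{lemma}

\begin{proof}
Each $h\in\HH_\phi$ preserves $L(T)$, so it descends to a homeomorphism of $\widehat T$ by Proposition~\ref{prop:Q}(1). It preserves $\Lambda$, since this is the set of accumulation points of $L(T_-)$. The leaf line of $(\xi,\eta)$ is the open segment between $\Q_T(\xi)$ and $\Q_T(\eta)$, so $h$ permutes the leaf lines. Their union is $T$, because every edge of $\tr$ lies in a leaf.

If $h$ fixes $T$ pointwise, then it fixes the ends of all leaf lines. By Proposition~\ref{prop:Q}(2) it fixes the endpoints of all leaves, and these are dense in $\partial\F$.
\end{proof}

\begin{definition}[Bispecial segments]
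A \emph{leaf segment} is a nondegenerate compact arc $J$ contained in a leaf line. Its \emph{hull} $J^*$ is the intersection of all leaf lines containing $J$. We call $J$ \emph{bispecial} if $J=J^*$, and write $\B$ for the set of bispecial segments.
\end{definition}

The definition does not mention the metric. Hence $\HH_\phi$ acts on $\B$, preserving inclusion. We nevertheless use the length $|J|$ to study this partially ordered set.

\begin{lemma}\label{lem:hull}
There is $C\ge1$ such that $|J^*|\le C|J|$ for every leaf segment $J$.
\end{lemma}

\begin{proof}
After applying a power of $\Phi$ we may assume that $1\le|J|<\lambda$. Then $J\subset\pi(P)$, where $P$ is an edge path of bounded length in some leaf $\ell$. There are finitely many such paths $P$ up to the action of $\F$, so it suffices to find two leaves containing $P$ whose leaf lines have compact intersection.

Infinitely many leaves contain $P$, because $\Lambda$ has no isolated leaves. A leaf sharing an endpoint with $\ell$ has both endpoints in the fiber of $\Q_{T_-}$ containing the endpoints of $\ell$. This fiber is finite. So some leaf $\ell'\supset P$ shares no endpoint with $\ell$. By Proposition~\ref{prop:Q}(2), the lines $\pi(\ell)$ and $\pi(\ell')$ have no common end, and their intersection is compact.
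\end{proof}

It follows that $J^*\in\B$ for every leaf segment $J$. We record two further consequences.
\begin{itemize}
\item If $I,I'\in\B$ and $I\cap I'$ is nondegenerate, then $I\cap I'\in\B$. Indeed, its hull lies in both $I^*=I$ and $(I')^*=I'$.
\item Every nondegenerate arc in $T$ contains a bispecial segment. The arc is covered by the images of finitely many edges, so it contains a leaf segment $J_1$. The hull of a sufficiently short segment about the midpoint of $J_1$ lies in $J_1$.
\end{itemize}

Next we observe that long overlaps in $T$ come from overlaps in $\tr$.

\begin{lemma}\label{lem:lift}
Let $\ell,\ell'$ be leaves and let $y\in\ell$. If $\pi(\ell)\cap\pi(\ell')$ contains a segment of radius greater than $C_0$ centered at $\pi(y)$, then $y\in\ell'$.
\end{lemma}

\begin{proof}
Let $a,b\in\ell$ and $a',b'\in\ell'$ map to the endpoints of this segment, with $\pi(a)=\pi(a')$ and $\pi(b)=\pi(b')$. Let $p$ and $q$ be the points of $\ell$ nearest to $a'$ and $b'$. Since $p\in[a,a']$, Proposition~\ref{prop:iwip}(2) gives $d(a,p)=d(\pi(a),\pi(p))\le C_0$. Similarly $d(b,q)\le C_0$. Thus $y$ lies strictly between $p$ and $q$, and so $y\in[a',b']\subset\ell'$.
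\end{proof}

\begin{lemma}\label{lem:finite}
The group $G_\phi$ acts freely on $\B$ with finitely many orbits. Moreover, for each $I\in\B$ and $A\ge1$, only finitely many $I'\in\B$ are nested with $I$ and satisfy $|I|/A\le|I'|\le A|I|$.
\end{lemma}

\begin{proof}
An element of $G_\phi$ preserving a segment has ratio $1$, so it lies in $\F$. It also fixes the midpoint, so it is trivial.

For a vertex $y\in\tr$ and $R>0$, let $\B(y,R)$ be the set of $I\in\B$ such that $|I|\le R$, $\pi(y)\in I$, and every leaf whose leaf line contains $I$ passes through $y$. This set is finite. To see this, note that the leaves through $y$ meet the ball of radius $R$ about $y$ in only finitely many distinct arcs. Since $I=I^*$, each $I\in\B(y,R)$ is the intersection of the images of some of these arcs.

Fix $D$ greater than $2C_0$ plus the length of any edge of $\tau$. Suppose that $I\in\B$ has $|I|\ge D$, and lift it to an arc $\widetilde I$ in a leaf. Then $\widetilde I$ contains a vertex $y$ at distance more than $C_0$ from its endpoints. By Lemma~\ref{lem:lift},
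\begin{equation}\label{eq:anchor}
I'\in\B(y,|I'|)\qquad\text{for every } I'\in\B \text{ with } I\subset I'.
\end{equation}
Every $G_\phi$--orbit contains a segment with $D\le|I|<\lambda D$, and $\tr$ has finitely many $\F$--orbits of vertices. So \eqref{eq:anchor}, with $I'=I$, shows that there are finitely many orbits.

For the last assertion, apply a power of $\Phi$ so that $|I|/A\ge D$. The relevant segments $I'\supset I$ all belong to $\B(y,A|I|)$. Each relevant $I'\subset I$ lifts to a subarc of $\widetilde I$, and so belongs to $\B(y',|I|)$ for one of the finitely many vertices $y'\in\widetilde I$.
\end{proof}

Let $X$ be the graph whose vertices are the oriented bispecial segments, with two kinds of edges. We join the two orientations of each segment. We also join $I$ to $I'$ if $I\subsetneq I'$, their orientations agree, and no bispecial segment lies strictly between them. The group $\HH_\phi$ acts on $X$ by graph automorphisms.

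\begin{proposition}\label{prop:graph}
The graph $X$ is connected and locally finite.
\end{proposition}

\begin{proof}
Suppose that $I\subset I'$ are bispecial and $|I'|>2C|I|$. Choose an arc $J$ with $I\subset J\subset I'$ and $|J|=2|I|$. Then $J^*\subset I'$ and $|J^*|\le2C|I|$, so $J^*$ lies strictly between $I$ and $I'$. The lengths of adjacent vertices therefore have ratio at most $2C$. Local finiteness now follows from Lemma~\ref{lem:finite}.

By the same lemma, only finitely many bispecial segments lie between two nested ones. So nested segments lie in the same component of $X$. Hence so do any two bispecial segments with nondegenerate intersection.

Now let $I,I'\in\B$ be arbitrary. Choose an arc $J$ that meets each of them in a nondegenerate arc, and cover $J$ as in Proposition~\ref{prop:iwip}(3). This produces a chain
\begin{equation}\label{eq:chain}
I,\ w_1I,\ \dots,\ w_mI,\ I'\qquad(w_i\in\F)
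\end{equation}
in which consecutive terms have nondegenerate intersection. Thus $X$ is connected.
\end{proof}

For $I\in\B$, let $K_I\le\HH_\phi$ be the stabilizer of a vertex of $X$ obtained by orienting $I$. It does not depend on the orientation.

\begin{lemma}\label{lem:pointwise}
The group $K_I$ fixes $I$ pointwise. In particular, $K_I\le K_J$ for every bispecial segment $J\subset I$.
\end{lemma}

\begin{proof}
For each $r$, consider the bispecial subsegments of $I$ within distance $r$ of $I$ in $X$. Their endpoints form a finite $K_I$--invariant subset of $I$. As $K_I$ preserves the linear order on $I$, it fixes each of these points. Since $X$ is connected, $K_I$ fixes the endpoints of all bispecial subsegments of $I$. These are dense in $I$, and an order-preserving bijection of an interval fixing a dense set is the identity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:top}]
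Let $\mathcal A$ be the closure of the image of $\HH_\phi$ in $\Aut(X)$. By Proposition~\ref{prop:graph}, it is a locally compact group whose vertex stabilizers $\mathcal A_I$ are compact and open. By Lemma~\ref{lem:finite}, $G_\phi$ is a cocompact lattice in $\mathcal A$, so $\mathcal A$ is unimodular. Let $\mu$ be a Haar measure. Then $\mu(\mathcal A_I)$ depends only on the $G_\phi$--orbit of $I$, and so takes finitely many values. Choose $I\in\B$ for which it is maximal.

The image of $K_I$ is dense in $\mathcal A_I$, and similarly for every other vertex. If $J\subset I$ is bispecial, Lemma~\ref{lem:pointwise} therefore gives $\mathcal A_I\le\mathcal A_J$. The orbits of the oriented segment $I$ under $K_J$ and under $\mathcal A_J$ coincide. Hence
\[[K_J:K_I]=[\mathcal A_J:\mathcal A_I]=\mu(\mathcal A_J)/\mu(\mathcal A_I)\le1,\]
and $K_J=K_I$. The same conclusion holds with any $\F$--translate of $I$ in place of $I$.

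If two translates $wI$ and $w'I$ have nondegenerate intersection $J$, then $J$ is bispecial, and so $K_{wI}=K_J=K_{w'I}$. The chains \eqref{eq:chain} now show that $K_{wI}=K_I$ for all $w\in\F$. The translates of $I$ cover $T$ by indecomposability. Thus $K_I$ fixes $T$ pointwise, and it is trivial by Lemma~\ref{lem:action}.

The group $\HH_\phi$ consequently acts freely on one of its vertex orbits in $X$. This orbit is a finite union of $G_\phi$--orbits, so $[\HH_\phi:G_\phi]<\infty$.
\end{proof}

\section{Quasi-isometries that descend through the Cannon--Thurston map}

We now combine Theorem~\ref{th:top} with Theorem~\ref{th:DKT}. The goal of this section is the following result.

\begin{theorem}\label{th:ct}
Let $\Gamma\le\Out(\F)$ and $\Gamma'\le\Out(\F')$ be infinite, purely atoroidal and convex cocompact, with $\Gamma'$ virtually free. Suppose that the boundary map $\alpha$ of a quasi-isometry $\F\to\F'$ descends through the Cannon--Thurston maps to a homeomorphism $\partial E_\Gamma\to\partial E_{\Gamma'}$. Then $\alpha$ is induced by an isomorphism between finite-index subgroups of $\F$ and $\F'$.
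\end{theorem}

The hypothesis says that $\alpha$ carries one Cannon--Thurston relation onto the other. We first recover individual laminations from their union. Write $T'_z$, for $z\in\partial\Gamma'$, for the trees associated to $\Gamma'$.

\begin{lemma}\label{lem:separate}
In the situation of Theorem~\ref{th:ct}, let $\phi\in\Gamma$ have infinite order, with trees $T_\pm$. Then each of $\alpha(L(T_+))$ and $\alpha(L(T_-))$ equals $L(T'_z)$ for some $z\in\partial\Gamma'$.
\end{lemma}

\begin{proof}
By symmetry it suffices to treat $T_-$. By Proposition~\ref{prop:iwip}(5), any two leaves of $\Lambda_+$ are joined by a finite chain of leaves in which consecutive leaves share an edge. Apply this to the $\Phi^{-k}$--images of two given leaves, and then apply $\Phi^k$ to the chain. The train track map stretches leaves by $\lambda$ without cancellation. So the given leaves are joined by chains in which all consecutive overlaps are as long as we please. Since $\alpha$ is a qi map, $\alpha(\Lambda_+)$ has the same property.

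A partition of $\partial\Gamma'$ into two closed sets divides the Cannon--Thurston relation of $E_{\Gamma'}$ into two disjoint laminations. Overlaps between these have bounded length, so $\alpha(\Lambda_+)$ lies in one of them. As $\partial\Gamma'$ is totally disconnected, $\alpha(\Lambda_+)\subset L(T'_z)$ for a single $z$. Every leaf of $L(T_-)$ shares an endpoint with a leaf of $\Lambda_+$, while distinct laminations $L(T'_z)$ share no endpoints. Hence $\alpha(L(T_-))\subset L(T'_z)$.

Thus $\alpha$ induces a continuous map $j\colon\widehat T_-\to\widehat T'_z$, and it remains to prove that $j$ is injective. Suppose that $j(x)=j(y)$ with $x\ne y$. Then $j$ also identifies two distinct interior points $x',y'$ of $[x,y]$. This is clear if $j$ is constant on $[x,y]$. Otherwise, choose $m\in[x,y]$ with $j(m)\ne j(x)$; any point strictly between $j(x)$ and $j(m)$ has preimages in both $(x,m)$ and $(m,y)$.

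Choose $\xi,\eta\in\partial\F$ mapping to $x',y'$. Then $(\alpha\xi,\alpha\eta)\in L(T'_z)$, so $(\xi,\eta)\in L(T_u)$ for some $u\in\partial\Gamma$. The point $\xi$ is proximal for $L(T_u)$. It is also proximal for $L(T_-)$, because $x'\in\overline T_-$. Proposition~\ref{prop:Q}(4) gives $L(T_u)=L(T_-)$, which contradicts $x'\ne y'$.
\end{proof}

For $\phi$ atoroidal and fully irreducible, let $\CC_\phi$ be the group of qi maps of $\partial\F$ that preserve the Cannon--Thurston relation of $G_\phi$. Let $D_\infty$ be the group of isometries of $\Z$.

\begin{proposition}\label{prop:C}
The group $\CC_\phi$ contains $G_\phi$ with finite index. Moreover:
\begin{enumerate}
\item For each $K$, the $K$--qi maps in $\CC_\phi$ lie in finitely many left cosets of $\F$.
\item If $\alpha\colon\partial\F\to\partial\F'$ is a qi map and $\alpha^{-1}\F'\alpha\le\CC_\phi$, then $\alpha^{-1}\F'\alpha\cap\F$ has finite index in both $\alpha^{-1}\F'\alpha$ and $\F$.
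\item There is a homomorphism $\chi\colon\CC_\phi\to D_\infty$ whose kernel $\widehat\F_\phi$ contains $\F$ with finite index. The element $\chi(\Phi)$ is a nontrivial translation.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:separate}, applied with $\Gamma=\Gamma'=\langle\phi\rangle$, each element of $\CC_\phi$ preserves or interchanges $L(T_+)$ and $L(T_-)$. A subgroup of index at most $2$ thus lies in $\HH_\phi$, and it contains $G_\phi$. The first assertion follows from Theorem~\ref{th:top}.

For (1), we may now restrict to elements of $G_\phi$, after enlarging $K$. If an element of $\Phi^k\F$ is a $K$--qi map, then $\phi^k$ multiplies cyclically reduced lengths by at most $K$. For fixed $w\ne1$, the conjugacy classes $\phi^k([w])$ are pairwise distinct, and only finitely many conjugacy classes have length below a given bound. So there are finitely many possibilities for $k$.

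For (2), all elements of $\alpha^{-1}\F'\alpha$ are $K$--qi maps for a single $K$. By (1), the intersection with $\F$ has finite index in $\alpha^{-1}\F'\alpha$. It is therefore finitely generated and acts minimally on $\partial\F$. A finitely generated subgroup of $\F$ with full limit set has finite index.

For (3), observe that $\F$ has finitely many conjugates in $\CC_\phi$, each commensurable with $\F$ by (2). Their intersection $\F_1$ is normal in $\CC_\phi$ and has finite index in $\F$. The quotient $\CC_\phi/\F_1$ is virtually infinite cyclic, so it maps to $D_\infty$ with finite kernel. This defines $\chi$. The element $\chi(\Phi)$ has infinite order and is thus a translation. The finite group $\chi(\F)$ is normalized by this translation, and so is trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:ct}]
Choose $\phi\in\Gamma$ of infinite order. By Lemma~\ref{lem:separate}, the laminations $\alpha(L(T_\pm))$ are $\F'$--invariant. Hence $\alpha^{-1}\F'\alpha$ preserves $L(T_+)\cup L(T_-)$ and lies in $\CC_\phi$. By Proposition~\ref{prop:C}(2), $\alpha$ conjugates a finite-index subgroup of $\F$ onto one of $\F'$.
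\end{proof}

\section{Fiber-preserving quasi-isometries}

In this section we prove our main theorem and its corollary.

\begin{theorem}\label{th:qi}
Let $\Gamma\le\Out(\F)$ be finitely generated and contain an atoroidal fully irreducible element. For every fiber-preserving quasi-isometry $f\colon G\to E_\Gamma$ there are a finite-index subgroup $G_0\le G$ and a homomorphism $G_0\to E_\Gamma$, with finite kernel and finite-index image, at bounded distance from $f|_{G_0}$.
\end{theorem}

\begin{corollary}\label{cor:aut}
Every fiber-preserving quasi-isometry of $\Aut(\F)$ is within bounded distance of a left translation. The bound depends only on the quasi-isometry constants and the fiber-preserving constant.
\end{corollary}

\begin{convention}
Fix $\Gamma$ as in Theorem~\ref{th:qi}, an atoroidal fully irreducible element $\phi\in\Gamma$, and a word metric on $E=E_\Gamma$. We identify elements of $E$ with left translations. A \emph{$K$--fibered map} is a $(K,K)$--quasi-isometry of $E$ sending each coset of $\F$ to within Hausdorff distance $K$ of a coset.
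\end{convention}

Since $\F$ is normal, the Hausdorff distance between two of its cosets equals the distance between their images in $\Gamma$. It follows that a quasi-inverse of a fiber-preserving quasi-isometry is fiber-preserving. We also use the standard fact that a coarse equivalence between finitely generated groups is a quasi-isometry, with controlled constants.

Let $f$ be a $K$--fibered map. Its restriction to $\F$ is a finite distance from a coarse equivalence $\F\to\F$, and hence determines a qi map $\alpha_f$ of $\partial\F$. This map depends only on the bounded distance class of $f$, and $\alpha_{f\circ f'}=\alpha_f\alpha_{f'}$. For $x\in E$ we have $\alpha_x=x$, because $xw=(xwx^{-1})x$. If $f(1)\in\F$, then $\alpha_f$ is a $K'$--qi map with $K'$ depending only on $K$.

Let $N\le\Homeo(\partial\F)$ be the group of all the maps $\alpha_f$. It contains $E$.

\begin{proposition}\label{prop:normal}
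The normal closure $V$ of $\F$ in $N$ contains $\F$ with finite index.
\end{proposition}

\begin{proof}
Let $f$ be a fiber-preserving quasi-isometry of $E$, with quasi-inverse $\bar f$. By Proposition~\ref{prop:C}(3), it suffices to prove that $\alpha_f\F\alpha_f^{-1}\le\widehat\F_\phi$.

For $w\in\F$, put $v_w=f\circ w\circ\bar f$. The translation $w$ preserves every coset of $\F$. So $v_w(x)$ lies a uniformly bounded distance from $x\F$, for all $x\in E$. After a bounded perturbation we may assume that $v_w$ maps each coset into itself. It then restricts to a coarse equivalence of the subgroup $G_\phi$, with coarse inverse the restriction of $v_{w^{-1}}$. This restriction is a quasi-isometry of the hyperbolic group $G_\phi$, and induces a homeomorphism $\beta$ of $\partial G_\phi$.

Write $u=\alpha_{v_w}=\alpha_fw\alpha_f^{-1}$. If $x_n\in\F$ converges to $\xi\in\partial\F$, then $v_w(x_n)\in\F$ converges to $u(\xi)$. Taking limits in $G_\phi\cup\partial G_\phi$ gives $\ct(u(\xi))=\beta(\ct(\xi))$. Thus $u\in\CC_\phi$.

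By Proposition~\ref{prop:C}(2), the group $\alpha_f\F\alpha_f^{-1}$ is commensurable with $\F$. So $\chi(u)$ has finite order, and we need only exclude that it is a reflection. The maps $\Phi^{-m}\circ v_w\circ\Phi^m$, for $m\in\Z$, are fibered with the same constant and map $\F$ into itself. The elements
\[u^{-1}\Phi^{-m}u\Phi^m\in\CC_\phi\]
are therefore $K$--qi maps for a single $K$. By Proposition~\ref{prop:C}(1), they have finitely many images under $\chi$. If $\chi(u)$ were a reflection, these images would be the distinct translations $\chi(\Phi)^{2m}$. Hence $\chi(u)=1$.
\end{proof}

\begin{lemma}\label{lem:S}
For each $K$ there is a finite set $S_K\subset N$ such that
\[\alpha_f\,x\in f(x)\,S_K\]
for every $K$--fibered map $f$ and every $x\in E$.
\end{lemma}

\begin{proof}
The map $f(x)^{-1}\circ f\circ x$ is $K$--fibered and fixes $1$, and its boundary map is $f(x)^{-1}\alpha_fx$. So it suffices to show that the $K$--fibered maps fixing $1$ have only finitely many boundary maps.

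Let $u$ be such a boundary map. It is induced by a quasi-isometry of $\F$ whose constants, and whose displacement of $1$, are bounded in terms of $K$. Consequently, $u$ and $u^{-1}$ send any compact set of distinct triples in $\partial\F$ into a compact set that is independent of $u$.

By Proposition~\ref{prop:normal}, the group $V$ acts properly discontinuously on distinct triples. For each generator $s$ of $\F$, the element $usu^{-1}$ lies in $V$ and moves a fixed triple within a fixed compact set. It thus belongs to a finite subset of $V$ independent of $u$. These conjugates determine $u$. Indeed, a homeomorphism commuting with $\F$ fixes the attracting fixed point of every nontrivial element, and so is the identity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:qi}]
Let $\bar f$ be a quasi-inverse of $f$, and for $g\in G$ put $f_g=f\circ g\circ\bar f$. These maps are $K$--fibered for a single $K$, and $\rho(g)=\alpha_{f_g}$ defines a homomorphism $\rho\colon G\to N$. The point $f_g(f(1))$ is a uniformly bounded distance from $f(g)$. Applying Lemma~\ref{lem:S} with $x=f(1)$, we obtain a finite set $S\subset N$ such that
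\begin{equation}\label{eq:rho}
\rho(g)\in f(g)\,S\qquad\text{for all }g\in G.
\end{equation}
The image of $\rho$ meets only finitely many right cosets of $E$, so $G_0=\rho^{-1}(E)$ has finite index in $G$. For $g\in G_0$, the element $f(g)^{-1}\rho(g)$ lies in the finite set $S\cap E$. Hence $\rho|_{G_0}$ is a bounded distance from the quasi-isometry $f|_{G_0}$. A homomorphism that is a quasi-isometry has finite kernel and finite-index image.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:aut}]
The group $\Out(\F)$ is finitely generated and contains atoroidal fully irreducible elements, and $\Aut(\F)$ is virtually torsion-free. By Theorem~\ref{th:qi}, a $K$--fibered map $f$ is thus a bounded distance from an isomorphism between finite-index subgroups of $\Aut(\F)$. Bridson and Wade \cite{BW} proved that, in rank at least $3$, every such isomorphism agrees on a finite-index subgroup with conjugation by some $a\in\Aut(\F)$. Hence $f$ is a bounded distance from left translation by $a$, and $\alpha_f=a$.

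In particular $N=\Aut(\F)$. Lemma~\ref{lem:S} now gives $ax\in f(x)S_K$ for all $x$, which bounds the distance in terms of $K$.
\end{proof}

\section{Minimal elements of fibered commensurability classes}\label{sec:min}

Consider pairs $(W,\psi)$, where $W$ is a finitely generated, nonelementary, virtually free group with no nontrivial finite normal subgroup, and $\psi\in\Out(W)$. We say that $(W_1,\psi_1)$ \emph{covers} $(W_2,\psi_2)$ if, for some embedding of $W_1$ as a finite-index subgroup of $W_2$, a representative of a positive power of $\psi_2$ restricts to a representative of $\psi_1$. \emph{Fibered commensurability} is the equivalence relation generated by covering. An element of a class is \emph{minimal} if every element of the class covers it.

\begin{theorem}\label{th:min}
The fibered commensurability class of an atoroidal fully irreducible element of $\Out(\F)$ has a minimal element, which is unique up to isomorphism.
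\end{theorem}

\begin{proof}
Let $\phi$ be the given element, and use the notation of Proposition~\ref{prop:C}. The group $\widehat\F=\widehat\F_\phi$ is virtually free. It acts faithfully on its boundary $\partial\F$, so it has no nontrivial finite normal subgroup. The translations in $\chi(\CC_\phi)$ form an infinite cyclic group. Choose $\widehat\Phi\in\CC_\phi$ mapping to the generator of which $\chi(\Phi)$ is a positive power. Let $\widehat\phi\in\Out(\widehat\F)$ be the class of conjugation by $\widehat\Phi$. Then $(\F,\phi)$ covers $(\widehat\F,\widehat\phi)$.

Let $(W,\psi)$ be any element of the class, and let $\Psi$ represent $\psi$. A chain of coverings identifies $\partial W$ with $\partial\F$. Under this identification, $W$ and $M=\langle W,\Psi\rangle$ become subgroups of $\Homeo(\partial\F)$ commensurable with $\F$ and $G_\phi$ respectively. The elements of $M$ are qi maps.

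The group $M$ is hyperbolic, and passing to a common finite-index subgroup identifies its Cannon--Thurston map with that of $G_\phi$. This map is $M$--equivariant \cite[Proposition 2.2]{DKT}, so $M\le\CC_\phi$. The finite group $\chi(W)$ is normalized by a nontrivial translation, and is therefore trivial. Hence $W$ is a finite-index subgroup of $\widehat\F$, and $\chi(\Psi)$ has infinite order. Since coverings involve only positive powers, $\chi(\Psi)$ translates in the same direction as $\chi(\Phi)$. Thus $\Psi\in\widehat\F\,\widehat\Phi^k$ for some $k\ge1$, and $(W,\psi)$ covers $(\widehat\F,\widehat\phi)$. This proves that $(\widehat\F,\widehat\phi)$ is minimal.

If $(W,\psi)$ is also minimal, then the two pairs cover each other. Their Euler characteristics are nonzero and multiplicative under finite index, so both embeddings are isomorphisms. Up to these isomorphisms, $\psi=\widehat\phi^{\,k}$ and $\widehat\phi=\psi^l$ with $k,l\ge1$. Then $\widehat\phi$ is conjugate to $\widehat\phi^{\,kl}$. Its exponential growth rate is greater than $1$, so $k=l=1$.
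\end{proof}

\end{document}
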